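\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Steady Euler flows, constant speed along streamlines and screw symmetry}
\author{Claude}
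\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gilbarg's problem asks for the steady Euler flows whose speed is constant along each streamline. We prove that a smooth flow of this kind in $\R^3$ with bounded vorticity is, near each point of an open dense set, either rectilinear or invariant under a one-parameter group of screw motions. If the speed is a function of the pressure, the same holds in any open set, with no assumption of compactness, completeness or analyticity. In particular, compactly supported flows of this kind are made of axisymmetric rings.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the steady Euler system
\begin{equation}\tag{SE}\label{SE}
(u\cdot\nabla)u=-\nabla p,\qquad \dv u=0\qquad\text{in }\Omega,
\end{equation}
under the side condition
\begin{equation}\tag{G}\label{G}
u\cdot\nabla|u|^2=0 .
\end{equation}
Here $\Omega\subset\R^3$ is open, the velocity $u$ and the pressure $p$ are of class $C^\infty$, and $\omega=\curl u$ is the vorticity. A trajectory of the first order equation $dx/dt=u(x)$ also solves Newton's equation $d^2x/dt^2=-\nabla p(x)$. Conservation of energy then shows that \eqref{G} is equivalent to $u\cdot\nabla p=0$. We put
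\[
\cO=\{x\in\Omega:\ \nabla p(x)\neq0\}.
\]
On this set $u\ne0$ and the streamlines have nonzero curvature. An \emph{isobar} is a connected component of a level set of $p$ in $\cO$.

\begin{definition}[localizable and isodynamic flows]
A solution of \eqref{SE} is called
\begin{itemize}
\item \emph{localizable} if it satisfies \eqref{G};
\item \emph{isodynamic} if it satisfies \eqref{G} and $\nabla|u|^2\times\nabla p=0$.
\end{itemize}
\end{definition}

\begin{remark}
(i) If $u$ is localizable, then $f(p)u$ solves \eqref{SE} for every smooth function $f$, with a new pressure. This is how Gavrilov \cite{Gav} obtained compactly supported solutions; see also \cite{CLV}.

(ii) The second name comes from plasma physics \cite{Pal}. A field $u$ with $\dv u=0$ and $\curl u\times u=\nabla P$ solves \eqref{SE} with $p=-P-|u|^2/2$. It is isodynamic if $|u|^2$ is a function of $P$.
\end{remark}

There are two elementary families of localizable flows. A \emph{rectilinear} flow has locally constant pressure and straight streamlines. A \emph{columnar} flow has the form $u_\theta(\varrho)e_\theta+u_3(\varrho)e_3$ in cylindrical coordinates $(\varrho,\theta,x_3)$. The known examples with more complicated streamlines are axisymmetric or helical \cite{Pal,Sch,Gav}. To cover these cases together, we call a flow \emph{screw symmetric} on an open set if some Killing field $K\neq0$ of $\R^3$ satisfies $[K,u]=0$ and $K\cdot\nabla p=0$ there. Rotations and translations count as screw motions.

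We shall work under one of two conditions on a localizable flow:
\begin{itemize}
\item[$(C)$] $\omega\cdot\nabla p=0$ in $\Omega$;
\item[$(C^\star)$] every trajectory $x(\cdot)$ that starts in $\cO$ is defined for all $t\ge0$ and satisfies $\liminf_{t\to\infty}|\omega(x(t))|/t=0$.
\end{itemize}
Condition $(C)$ says exactly that the flow is isodynamic, and $(C^\star)$ implies $(C)$; see Lemma~\ref{transport}. Condition $(C^\star)$ holds if $\Omega=\R^3$ and $\omega$ is bounded. It also holds if $\Omega$ is a smooth bounded domain and $u$ is smooth up to $\partial\Omega$ and tangent to it.

\medskip
\emph{Earlier work and new results.} Condition \eqref{G} arose in work of Gilbarg \cite{Gil} and Prim \cite{Pri} as the only way in which the streamlines of a flow can fail to determine its velocity up to a constant factor. The classification of its solutions is known as Gilbarg's problem. The plane case, and the axisymmetric case without swirl, go back to those authors. For irrotational flows the answer is Hamel's theorem \cite{Ham}, proved in full by Marris \cite{Mar}.

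Rogers and Schief \cite{RS} and Schief \cite{Sch} reduced the three-dimensional problem to the Heisenberg spin equation with one constraint. Schief solved the constrained equation in the helical and axisymmetric classes, and recovered Palumbo's toroidal equilibrium \cite{Pal}. The symmetry theorems known to us for rotational flows are global. Palumbo and Balzano considered toroidal isodynamic equilibria (see the account in \cite{Sch}). Peralta-Salas and Slobodeanu \cite{PS} recently proved axisymmetry for analytic localizable flows in a bounded domain.

We show that the symmetry is forced by a local mechanism. On an open dense subset of $\Omega$,
\[
\text{isodynamic}\quad\Longrightarrow\quad\text{locally rectilinear or screw symmetric}
\]
(Theorem~\ref{main}). No boundary condition is imposed, the isobars need not be closed, and the flow need not be analytic. This has the following consequences.
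\begin{itemize}
\item[(a)] Every localizable flow satisfying $(C^\star)$ has the same structure (Theorem~\ref{global}). This answers Gilbarg's problem for flows of bounded vorticity in the whole space and for flows in a closed vessel.
\item[(b)] A compact isobar of a localizable flow is a torus of revolution, and the flow is axisymmetric near it (Corollary~\ref{tori}).
\item[(c)] In the whole space and for bounded vorticity, curved streamlines determine the velocity up to a constant factor wherever the flow has no screw symmetry (Corollary~\ref{same}).
\end{itemize}
One case of Gilbarg's problem is not settled here, namely local flows with $\omega\cdot\nabla p\ne0$. It is stated as Conjecture~\ref{conj}.

\medskip
\emph{Plan of the paper.} Section~\ref{basic} contains the identities on which the proofs rest. Subsection~\ref{ss1} is elementary. The reduction to the binormal flow in Subsection~\ref{ss2} is that of \cite{RS,Sch}, and the equations for curvature and torsion are due to Da Rios (see \cite{Has}). We prove both to fix our conventions. Subsection~\ref{ss3} derives three consequences of the constraint.

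Section~\ref{results} contains the main results. The decisive step is Proposition~\ref{wave}. There we continue the curvature and torsion of a streamline analytically, beyond the domain of the flow, up to a singularity that the third identity forbids.

\section{Basic properties of localizable flows}\label{basic}

\subsection{Quantities transported by the flow}\label{ss1}

We use two standard consequences of \eqref{SE}:
\begin{equation}\label{bern}
u\times\omega=\nabla\bigl(p+\tfrac12|u|^2\bigr),\qquad [u,\omega]=0 .
\end{equation}

\begin{lemma}[transport]\label{transport}
Let $u$ be localizable.
\begin{enumerate}
\item[(i)] The set $\cO$ is a union of trajectories, and the trajectories outside $\cO$ are straight or constant.
\item[(ii)] The function $\omega\cdot\nabla p$ is constant along trajectories, and
\[
u\cdot\nabla(u\cdot\omega)=-2\,\omega\cdot\nabla p .
\]
\item[(iii)] The flow is isodynamic if and only if $(C)$ holds.
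\item[(iv)] $(C^\star)$ implies $(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $u\cdot\nabla p=0$ gives a linear homogeneous differential equation for $\nabla p$ along each trajectory. Hence $\nabla p$ vanishes either everywhere or nowhere on it. In the first case the acceleration is zero. This proves (i).

Since $u$ and $\omega$ commute and $u\cdot\nabla p=0$, we have $u\cdot\nabla(\omega\cdot\nabla p)=0$. Moreover
\[
u\cdot\nabla(u\cdot\omega)=-\omega\cdot\nabla p+u\cdot(\omega\cdot\nabla)u
=-\omega\cdot\nabla p+\omega\cdot\nabla\tfrac12|u|^2 .
\]
The last term equals $-\omega\cdot\nabla p$ by \eqref{bern}, which proves (ii).

Taking the cross product of the first equation in \eqref{bern} with $\nabla p$ gives
\[
\tfrac12\nabla|u|^2\times\nabla p=-(\omega\cdot\nabla p)\,u .
\]
As $u\neq0$ on $\cO$, this proves (iii).

By (ii), $u\cdot\omega$ is an affine function of time along each trajectory, with slope $-2\,\omega\cdot\nabla p$. Since $|u|$ is constant along the trajectory, $(C^\star)$ forces the slope to vanish.
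\end{proof}

\subsection{Isobars and the binormal flow}\label{ss2}

In the rest of Section~\ref{basic} the flow is isodynamic and we work near a point of $\cO$. There $|u|$ is a function of $p$, so we can define $z=-\int|u|^{-2}\,dp$.

Let $(\bt,\bn,\bb)$ be the Frenet frame of the streamlines, with $\bt=u/|u|$. Let $\kappa>0$ and $\tau$ be their curvature and torsion. Then
\begin{equation}\label{unit}
(\bt\cdot\nabla)\bt=\kappa\bn=\nabla z,\qquad \dv\bt=0 .
\end{equation}
We set
\[
c=-\tfrac12\,\bt\cdot\curl\bt .
\]
The functions $\kappa,\tau,c$ are defined on all of $\cO$.

\begin{lemma}[adapted coordinates]\label{coord}
One has $\bt\cdot\nabla c=0$. There are local coordinates $(s,\sigma,z)$ in which the position vector $r$ satisfies
\begin{equation}\label{r}
r_s=\bt,\qquad r_\sigma=\kappa\bb=r_s\times r_{ss},\qquad r_z\cdot\bn=1/\kappa .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{unit}, $\bt$ is itself a localizable solution of \eqref{SE}, with pressure $-z$. From $\curl\bt\times\bt=\kappa\bn$ we get
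\[
\curl\bt=-2c\,\bt+\kappa\bb ,
\]
which is orthogonal to $\nabla z$. Lemma~\ref{transport}(ii), applied to $\bt$, gives $\bt\cdot\nabla c=0$.

Since $[\bt,\curl\bt]=0$, it follows that $[\bt,\kappa\bb]=0$. Both fields are tangent to the isobars. Applying their flows to a transversal curve parametrized by $z$ gives the coordinates. The last relation in \eqref{r} is $\nabla z\cdot r_z=1$.
\end{proof}

From now on a prime denotes $\partial_s=\bt\cdot\nabla$, and
\[
a=\kappa'/\kappa,\qquad \mu=a'+a^2-\tau^2 .
\]

\begin{lemma}[Da Rios equations]\label{darios}
Besides the Frenet equations $\bt'=\kappa\bn$, $\bn'=-\kappa\bt+\tau\bb$, $\bb'=-\tau\bn$, one has
\begin{equation}\label{frame}
\bt_\sigma=-\kappa\tau\,\bn+\kappa'\bb,\qquad
\bn_\sigma=\kappa\tau\,\bt+\mu\,\bb,\qquad
\bb_\sigma=-\kappa'\bt-\mu\,\bn,
\end{equation}
\begin{equation}\label{DR}
\kappa_\sigma=-2\kappa'\tau-\kappa\tau',\qquad \tau_\sigma=\mu'+\kappa\kappa' .
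\end{equation}
\end{lemma}

\begin{proof}
The first formula is $\bt_\sigma=(\kappa\bb)'$. Differentiating it in $s$ gives
\[
(\kappa\bn)_\sigma=\kappa^2\tau\,\bt-(2\kappa'\tau+\kappa\tau')\,\bn+\kappa\mu\,\bb .
\]
This yields $\kappa_\sigma$ and $\bn_\sigma$, and then $\bb_\sigma$ by orthonormality. The formula for $\tau_\sigma$ is the $\bb$-component of $(\bn')_\sigma=(\bn_\sigma)'$.
\end{proof}

\subsection{Three identities on an isobar}\label{ss3}

Fix an isobar, on which $c=c(\sigma)$ locally. A dot denotes the derivative $\partial_\sigma-2c\,\partial_s$. If $\xi=s+2\int c\,d\sigma$, then prime and dot are the partial derivatives in the coordinates $(\xi,\sigma)$. In particular they commute. Define
\[
m=\kappa^2/4,\qquad v=\tau+c,\qquad W=a+iv,\qquad e=|W|^2,\qquad R=e+m .
\]

\begin{lemma}[first identity]\label{first}
One has
\begin{equation}\label{evol}
m'=2am,\qquad \dot m=-2m(v'+2av),\qquad \dot W=i\,(W'+W^2-2e)',
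\end{equation}
and
\begin{equation}\label{id1}
R'=-\tfrac12\,c_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The formulas for $m$ follow from the definitions and \eqref{DR}. The same equations give
\begin{equation}\label{av}
\dot a=-(v'+2av)',\qquad \dot v=c_\sigma+(a'+a^2-v^2+2m)' .
\end{equation}
We obtain a second expression for $\dot v$ from the neighbouring isobars. By \eqref{r} we can write
\[
V:=r_z=\alpha\,\bt+\kappa^{-1}\bn+\kappa\gamma\,\bb
\]
for some functions $\alpha,\gamma$. Since $V'=\bt_z$ is orthogonal to $\bt$, we have $\alpha'=1$ and
\[
V'=F\bn+G\bb,\qquad F=\kappa\alpha-a/\kappa-\kappa\tau\gamma,\qquad G=(\kappa\gamma)'+\tau/\kappa .
\]
Differentiating $r_\sigma=r_s\times r_{ss}$ in $z$ gives $V_\sigma=V'\times\kappa\bn+\bt\times V''$. By \eqref{frame}, the $\bt$- and $\bb$-components of this equation are
\[
\alpha_\sigma+\tau-\kappa\kappa'\gamma=-\kappa G,\qquad
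\alpha\kappa'+\mu/\kappa+(\kappa\gamma)_\sigma=F'-\tau G .
\]
We substitute $F$ and $G$, and use \eqref{DR} and $(a/\kappa)'=(a'-a^2)/\kappa$. The result is
\begin{equation}\label{gam}
\kappa^2\gamma'=-\alpha_\sigma-2\tau,\qquad \gamma_\sigma+2\tau\gamma'=1-2a'/\kappa^2 .
\end{equation}

Next, $\bn\cdot\nabla=\kappa(\partial_z-\alpha\partial_s-\gamma\partial_\sigma)$ and $\bb\cdot\nabla=\kappa^{-1}\partial_\sigma$. Hence
\[
-2c=\bb\cdot(\bn\cdot\nabla)\bt-\bn\cdot(\bb\cdot\nabla)\bt
=\kappa(G-\gamma\kappa')+\tau=\kappa^2\gamma'+2\tau=-\alpha_\sigma .
\]
Thus \eqref{gam} becomes
\[
\gamma'=-\frac{v}{2m},\qquad \dot\gamma=1+\frac{2v^2-a'}{2m}.
\]
Equating the mixed derivatives of $\gamma$ and multiplying by $2m$, we find
\[
-\dot v-2v(v'+2av)=4vv'-a''-2a(2v^2-a'),
\]
that is,
\begin{equation}\label{vdot}
\dot v=(a'-a^2-3v^2)' .
\end{equation}
This and the formula for $\dot a$ are the equation for $W$ in \eqref{evol}. Subtracting \eqref{vdot} from the second equation in \eqref{av} gives \eqref{id1}.
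\end{proof}

We now put
\[
\eps=R'/2=-c_\sigma/4,\qquad S=av'-va'+(2e+m)v .
\]

\begin{lemma}[second identity]\label{second}
One has $\dot R=-2S'$. Consequently, on a coordinate rectangle in $(\xi,\sigma)$, the functions $R$, $S$ and $\dot S$ are polynomials in $\xi$, of degrees at most $1$, $2$ and $2$, with coefficients smooth in $\sigma$.
\end{lemma}

\begin{proof}
By \eqref{av} and \eqref{vdot},
\[
a\dot a+v\dot v=-(av'-va')'-2a^2v'-4aa'v-6v^2v'=-(av'-va'+2ev)' .
\]
By \eqref{evol}, $\dot m/2=-(mv)'$. Adding these gives $\dot R/2=-S'$. The last assertion follows because $R'=2\eps$ depends only on $\sigma$.
\end{proof}

On the open set where $e>0$ we define $\lambda=m/e$ and
\[
\Xi=A+iB:=\frac{W'}{W}+2iv .
\]
Thus $e'=2eA$ and $(\arg W)'=B-2v$. The definitions of $\eps$ and $S$ give $eA=\eps-ma$ and $eB=S-mv$, that is,
\begin{equation}\label{Xi}
e\,\Xi=\eps+iS-mW .
\end{equation}
We also write
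\begin{equation}\label{IJ}
J+iI:=\Xi W=W'+W^2-e,\qquad\text{so that}\qquad I=v'+2av .
\end{equation}

\begin{lemma}[third identity]\label{third}
Where $e>0$ one has $\dot W/W=M-iN$, with
\begin{equation}\label{MN}
M=\lambda I-S'/e,\qquad N=|\Xi|^2+2m+(\lambda+2)J .
\end{equation}
Moreover,
\begin{equation}\label{id3}
\dot S+4BS'=4\eps\,\bigl(|\Xi|^2-e\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{Xi}. Since $\eps'=0$ and $2aW+W'=\Xi W+2e$, we get
\begin{equation}\label{Xip}
\Xi'=iS'/e-2A\,\Xi-\lambda\,\Xi W-2m .
\end{equation}
By \eqref{evol} and \eqref{IJ}, $\dot W=i(\Xi W-e)'$. Hence
\[
\dot W/W=i\bigl[\Xi'+\Xi^2-2iv\,\Xi-2A\overline W\bigr].
\]
We insert \eqref{Xip} and use $\Xi^2-2A\,\Xi=-|\Xi|^2$ and $iv\,\Xi+A\overline W=J$. This gives \eqref{MN}.

Now write $S=e(\arg W)'+(2e+m)v$. We have $\dot e=2eM$ and $\dot m=-2mI$, and the dot derivative of $\arg W$ is $-N$. Therefore
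\[
\dot S=2eMB-eN'-2mIv+(2e+m)\dot v .
\]
Here $\dot v=J'-2eA$ and $\lambda'=2\lambda(a-A)$. Since $2e+m=e(\lambda+2)$, the terms containing $J'$ cancel, and
\[
\dot S/e=2MB-2\lambda Iv-(|\Xi|^2)'-4ma-2\lambda(a-A)J-2(\lambda+2)eA .
\]
From \eqref{Xip},
\[
(|\Xi|^2)'=2BS'/e-(4A+2\lambda a)|\Xi|^2-4mA .
\]
Substituting this and the value of $M$, we obtain
\begin{align*}
\dot S/e={}&-4BS'/e+2\lambda(AJ+BI)-2\lambda(aJ+vI)\\
&+(4A+2\lambda a)|\Xi|^2+2mA-4ma-4eA .
\end{align*}
Finally,
\[
AJ+BI=\re(\overline\Xi\,\Xi W)=a|\Xi|^2,\qquad aJ+vI=\re(\overline W\,\Xi W)=eA .
\]
Thus $\dot S/e=-4BS'/e+4(A+\lambda a)(|\Xi|^2-e)$. Since $A+\lambda a=\eps/e$, this is \eqref{id3}.
\end{proof}

\section{Main results}\label{results}

\subsection{The case of isodynamic flows}

Throughout this subsection the flow is isodynamic. We first show that curvature and torsion are travelling waves on each isobar.

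\begin{proposition}[travelling waves]\label{wave}
On a connected open subset of an isobar where $e>0$, the functions $c$, $R$, $S$ and
\[
k:=(S-2mv)/e
\]
are constant, and
\begin{equation}\label{tw}
\dot W+kW'=0,\qquad \dot m+km'=0 .
\end{equation}
With $D=S-kR$ one has
\begin{equation}\label{cubic}
v=\frac k2+\frac{D}{2m},\qquad (m')^2=\mathcal P(m):=4m^2(R-m)-(D+km)^2 .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to work on a coordinate rectangle in $(\xi,\sigma)$ on which $e>0$.

\smallskip
\emph{Step 1: $\eps=0$.} Fix $\sigma$ and suppose that $\eps\ne0$. By Lemma~\ref{second}, $R$, $S$ and $\dot S$ are polynomials in $\xi$, so they are defined for all $\xi\in\R$. By \eqref{Xi}, the function $\xi\mapsto W$ solves
\begin{equation}\label{ode}
W'=W\,(\Xi-2i\im W),\qquad
\Xi=\frac{\eps+iS(\xi)-\bigl(R(\xi)-|W|^2\bigr)W}{|W|^2}.
\end{equation}
This differential equation is real analytic on $\R\times(\C\setminus\{0\})$. Extend $W$ to its maximal solution, which is real analytic. Both sides of \eqref{id3} are real analytic functions of $(\xi,W)$, so \eqref{id3} holds along the whole maximal solution.

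Along any solution of \eqref{ode}, the function $m=R-|W|^2$ satisfies $m'=2m\re W$. It therefore stays positive, and
\[
0<|W(\xi)|^2<R(\xi)
\]
on the maximal interval. The polynomial $R$ is affine with slope $2\eps\neq0$. Hence the interval has a finite endpoint $\xi_*$ on the side where $R$ decreases.

The solution is bounded near $\xi_*$ and cannot be continued past it. So $W(\xi_j)\to0$ for some sequence $\xi_j\to\xi_*$. Along this sequence
\[
|W|^2\,|\Xi|\longrightarrow|\eps+iS(\xi_*)|\ge|\eps|>0 ,
\]
and thus $|\Xi|\to\infty$. Dividing \eqref{id3} by $|\Xi|^2$ and passing to the limit gives $0=4\eps$, a contradiction.

We conclude that $c$ is constant, that $R$ and $S'=-\dot R/2$ depend only on $\sigma$, and that $A=-\lambda a$. By \eqref{Xi},
\begin{equation}\label{kk}
k=B-\lambda v=2B-S/e,\qquad I=Av+Ba=ka .
\end{equation}
Differentiate $ek=S-2mv$, using $e'=-2ma$ and $(mv)'=mI$. This gives
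\begin{equation}\label{kp}
ek'=S' .
\end{equation}

\emph{Step 2: $S'=0$.} Fix $\sigma$ and suppose that $S'\neq0$. Then $S$ is a nonconstant affine function of $\xi$. By \eqref{id3}, $B=-\dot S/(4S')$ is affine as well. From \eqref{kk} and \eqref{kp},
\[
(S^2/e)'=S\,(2B'-k')+SS'/e=2B'S .
\]
Therefore $S^2/e=C_1S^2+C_0$, where $C_1=B'/S'$ and $C_0$ are constants, not both zero. So
\[
e=\frac{S^2}{C_1S^2+C_0}
\]
is a rational function of $\xi$. Taking absolute values in $mW=iS-e\,\Xi$ gives
\begin{equation}\label{rat}
(R-e)^2e=\tfrac14(e')^2+(S-eB)^2 .
\end{equation}
This is an identity between rational functions, so it also holds for complex $\xi$. There are three cases.
\begin{itemize}
\item If $C_0\ne0$ and $C_1\neq0$, then $e$ has a simple pole. There $(e')^2$ has a pole of order four, while the other terms in \eqref{rat} have poles of order at most three. This is impossible.
\item If $C_0\ne0$ and $C_1=0$, then $B$ is constant and $e$ is a polynomial of degree two. The left side of \eqref{rat} has degree six and the right side has degree at most four. This is impossible.
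\item If $C_0=0$, then $e$ is constant in $\xi$. From $e'=-2ma$ we get $a=0$, so $W$ is constant in $\xi$. By \eqref{evol}, $\dot m=\dot W=0$ for this value of $\sigma$. Hence $S'=-\dot R/2=0$, contrary to the assumption.
\end{itemize}
So $S'=0$ throughout the rectangle. Then $R$ is constant by Lemma~\ref{second}, and $S$ is constant by \eqref{id3}.

\smallskip
\emph{Step 3: conclusion.} We have $A=-\lambda a$, $J=-\lambda a^2-Bv$ and $m=\lambda(a^2+v^2)$. Formulas \eqref{MN} and \eqref{kk} then give
\[
M=\lambda ka=-kA,\qquad N=B^2-(\lambda+2)Bv+2\lambda v^2=k(B-2v).
\]
Since $W'/W=A+i(B-2v)$, this proves $\dot W=-kW'$.

Both $m=R-|W|^2$ and $k$ are now functions of $W$ alone. Hence $\dot m=-km'$ and $\dot k=-kk'$. By \eqref{kp}, $k'=0$, so $k$ is constant. Finally, $2mv=S-ke=D+km$ and $(m')^2=4m^2(e-v^2)$. These are the two formulas in \eqref{cubic}.
\end{proof}

We divide $\cO$ into the two sets
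\[
\cH=\{x\in\cO:\ (m',m'')\neq(0,0)\},\qquad \cC=\cO\setminus\cH .
\]
The set $\cH$ is open.

\begin{proposition}[two kinds of isobars]\label{kinds}
Each isobar $\Sigma$ is contained either in $\cH$ or in $\cC$.
\begin{enumerate}
\item[(i)] If $\Sigma\subset\cC$, then $\kappa$ and $\tau$ are constant on $\Sigma$, and $\Sigma$ is an open subset of a circular cylinder.
\item[(ii)] If $\Sigma\subset\cH$, there is a constant $\nu$ such that $X=\kappa\bb+\nu\bt$ annihilates $\kappa$ and $\tau$ on $\Sigma$. The field $X$ is the restriction to $\Sigma$ of a Killing field $K$ of $\R^3$. Every Killing field tangent to a nonempty open subset of $\Sigma$ is a constant multiple of $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near a point of $\Sigma$ where $m'\ne0$ we have $e>0$, so Proposition~\ref{wave} applies. Near a point where $m'=0$ and $m''\neq0$, the zero set of $m'$ is a smooth curve, and the proposition applies on each side of it. The constants $c,R,S$ on the two sides agree by continuity. So do the constants $k$, since both equal $-\dot m'/m''$ on the curve.

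Hence \eqref{tw} and \eqref{cubic} hold, with fixed constants, on each component $U$ of $\Sigma\cap\cH$. Since $\{m'\neq0\}$ is dense in $U$, we also have
\begin{equation}\label{mpp}
m''=\tfrac12\,\frac{d\mathcal P}{dm}(m)\qquad\text{on }U .
\end{equation}

Suppose that $U$ has a boundary point in $\Sigma$. There $m'=m''=0$, so the value $m_*>0$ of $m$ at that point is a multiple root of $\mathcal P$. Write $\mathcal P(m)=-4(m-m_*)^2(m-m_1)$. Then
\[
4m_*^2m_1=\mathcal P(0)=-D^2\le0 ,
\]
so $\mathcal P\le0$ on $(0,\infty)$. This forces $m'\equiv0$ on $U$, which contradicts $U\subset\cH$. Therefore $\Sigma\cap\cH$ is either empty or all of $\Sigma$.

\smallskip
(i) On $\Sigma$ we have $a=0$. Where $v\neq0$, Proposition~\ref{wave} gives $R'=0$ and hence $v'=0$. So $v'=0$ on all of $\Sigma$. By \eqref{evol} and \eqref{id1}, the functions $m$, $v$ and $c$ are constant, and so are $\kappa$ and $\tau$. By Lemma~\ref{darios}, the second fundamental form in the basis $(\bt,\bb)$ is
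\[
\begin{pmatrix}\kappa&-\tau\\-\tau&\tau^2/\kappa\end{pmatrix}.
\]
The principal curvatures are $0$ and a nonzero constant. Hence $\Sigma$ lies in a circular cylinder.

\smallskip
(ii) Put $\nu=k-2c$. By \eqref{tw}, the field $X=\partial_\sigma+\nu\partial_s$ annihilates $\kappa$ and $\tau$. So the coefficients in the Frenet equations, in \eqref{frame} and in the first two equations of \eqref{r} are invariant under $(s,\sigma)\mapsto(s+\nu h,\sigma+h)$. By uniqueness for this system,
\[
r(s+\nu h,\sigma+h)=g_h\,r(s,\sigma)
\]
locally, for rigid motions $g_h$ depending smoothly on $h$. Differentiating at $h=0$ shows that $X$ is locally the restriction of a Killing field. A Killing field that vanishes on a piece of a surface is zero. Thus a single field $K$ serves for all of $\Sigma$.

The metric of $\Sigma$ is $ds^2+\kappa^2d\sigma^2$, so its Gauss curvature is $-(a'+a^2)$. From $m''=2m(a'+2a^2)$ and \eqref{mpp} we get $a'+2a^2=2R-3m-kv$. Using $a^2=R-m-v^2$ and \eqref{cubic}, we find that the Gauss curvature equals
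\[
2m-\frac{D^2}{4m^2}+\frac{k^2}{4}-R .
\]
This is a strictly increasing function of $m$.

A Killing field $\widetilde K$ tangent to an open subset of $\Sigma$ preserves the Gauss curvature there, and hence preserves $m$. On a small disc where $m'\ne0$ it therefore equals $fX$ for some function $f$. Both $X$ and $fX$ are Killing fields of the induced metric, and $X\neq0$. Hence $df=0$, and $\widetilde K=fK$ on $\R^3$.
\end{proof}

\begin{remark}
The isobars in (ii) are swept out by vortex filaments that move without change of form. These filaments were described by Kida \cite{Kid}. Formula \eqref{cubic} gives their curvature and torsion in terms of elliptic functions.
\end{remark}

It remains to compare the symmetries of different isobars.

\begin{theorem}[symmetry of isodynamic flows]\label{main}
Let $(u,p)$ be a smooth isodynamic flow in an open set $\Omega\subset\R^3$.
\begin{enumerate}
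\item[(i)] The flow is screw symmetric on each component of $\cH$, for a Killing field that is unique up to a constant factor.
\item[(ii)] The flow is columnar near each interior point of $\cC$.
\item[(iii)] The flow is rectilinear in the interior of $\Omega\setminus\cO$.
\end{enumerate}
These three open sets have dense union in $\Omega$. In particular, near each point of an open dense set, the flow is rectilinear or screw symmetric.
\end{theorem}

\begin{proof}
(i) Work in a small box of adapted coordinates contained in $\cH$. On the isobar with label $z$, Proposition~\ref{kinds} provides a constant $\nu(z)$ and a Killing field $K_z$.

The function $\nu(z)$ is smooth, because $\nu=-m_\sigma/m'$ where $m'\neq0$, and $\nu=-m'_\sigma/m''$ where $m''\neq0$. A Killing field is determined linearly by its values at three non-collinear points. Hence $K_z$ depends smoothly on $z$.

At every point $x$ of the box we have $K_{z(x)}(x)\cdot\nabla z(x)=0$. Differentiating in the direction $\nabla z$ gives
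\[
|\nabla z|^2\,(\partial_zK_z)\cdot\nabla z+\bigl((\nabla z\cdot\nabla)K_z\bigr)\cdot\nabla z+\tfrac12K_z\cdot\nabla|\nabla z|^2=0 ,
\]
where in the second term $K_z$ is differentiated with its label fixed. That term vanishes because the derivative of a Killing field is skew-symmetric. The third term vanishes because $|\nabla z|=\kappa$ and $X\kappa=0$.

Thus the Killing field $\partial_zK_z$ is tangent to the isobar with label $z$. By Proposition~\ref{kinds}(ii), it is a multiple of $K_z$. It follows that $K_z=g(z)K$ for a fixed Killing field $K$ and a smooth function $g$ without zeros. In the box,
\[
K=\frac{\partial_\sigma+\nu(z)\,\partial_s}{g(z)} .
\]
This field commutes with $\bt=\partial_s$. It annihilates $p$ and $|u|$, which are functions of $z$. Hence $[K,u]=0$.

By Proposition~\ref{kinds}(ii), the line spanned by $K$ is the same in overlapping boxes. It is therefore constant on each component of $\cH$. The same proposition gives the uniqueness.

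\smallskip
(ii) Near an interior point of $\cC$, each isobar is a piece of a circular cylinder, and $|\nabla z|=\kappa$ is constant on it. So the isobars are parallel surfaces, that is, coaxial cylinders.

On a cylinder of radius $\varrho$, the normal curvature in a direction making an angle $\phi$ with the circles is $\cos^2\phi/\varrho$. In the direction $\bt$ it equals $\kappa$. Hence the angle of $\bt$ is constant on each cylinder. So is $|u|$, and the flow is columnar.

\smallskip
(iii) This follows from Lemma~\ref{transport}(i).

\smallskip
Finally, a point of $\Omega$ outside the three sets lies on the boundary of $\cO$ or on the boundary of $\cH$. Both boundaries are nowhere dense.
\end{proof}

\subsection{The case of complete streamlines}

We now drop the assumption that the speed is a function of the pressure.

\begin{theorem}[Gilbarg's problem for complete flows]\label{global}
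Let $(u,p)$ be a smooth solution of \eqref{SE} whose speed is constant along each streamline. Assume $(C^\star)$. Then the flow is isodynamic, and all conclusions of Theorem~\ref{main} hold. This applies in particular in the following cases:
\begin{enumerate}
\item[(i)] $\Omega=\R^3$ and $\omega$ is bounded;
\item[(ii)] $\Omega$ is a smooth bounded domain, and $u$ is smooth in $\overline\Omega$ and tangent to $\partial\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{transport}(iii), (iv) and Theorem~\ref{main}. In case (i), each trajectory has constant speed and so exists for all time. In case (ii), the trajectories stay in $\Omega$ for all time and $\omega$ is bounded. So $(C^\star)$ holds in both cases.
\end{proof}

\begin{corollary}[axisymmetric rings]\label{tori}
Let $(u,p)$ be a smooth localizable flow.
\begin{enumerate}
\item[(i)] Every compact isobar is a torus of revolution, and the flow is axisymmetric in a neighbourhood of it.
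\item[(ii)] If $\Omega=\R^3$ and $u$ has compact support, then an open dense subset of $\{u\ne0\}$ is foliated by such tori. The flow is axisymmetric on each component of this subset.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) A compact isobar $\Sigma$ has a neighbourhood foliated by compact isobars. There $(C^\star)$ holds, so Theorem~\ref{main} applies. A compact surface is not an open subset of a cylinder, so $\Sigma\subset\cH$.

The Killing field $K$ is tangent to $\Sigma$ and hence has bounded orbits. It therefore generates the rotations about an axis. Since $K$ does not vanish on $\Sigma$, the axis misses $\Sigma$. Thus $\Sigma$ is a torus of revolution.

(ii) A nonconstant straight trajectory cannot stay in a compact set. So $\{u\neq0\}=\cO$ by Lemma~\ref{transport}(i). The pressure is constant outside a large ball. Hence its set of critical values is closed, and by Sard's theorem this set has measure zero.

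The preimage of the set of regular values is then open and dense in $\cO$. It is foliated by compact isobars, so it is contained in $\cH$. The claim follows from (i) and Theorem~\ref{main}(i).
\end{proof}

\begin{remark}
Different rings in (ii) may have different axes, since solutions with disjoint supports can be added. The corollary shows that localizable flows cannot supply a ring without rotational symmetry. Analyticity is not available in this setting, because the flows have compact support.
\end{remark}

By Lemma~\ref{transport}, the only localizable flows not covered by Theorem~\ref{main} are those for which the helicity density $u\cdot\omega$ varies linearly, with nonzero slope, along some streamline. We know no such flow, and we have not been able to exclude one locally.

\begin{conjecture}\label{conj}
Every smooth localizable flow in an open subset of $\R^3$ satisfies $\omega\cdot\nabla p=0$.
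\end{conjecture}

\subsection{Flows with the same streamlines}

We end with the question from which Gilbarg's problem arose. The first part of the proof below is the classical observation of \cite{Gil,Pri}.

\begin{corollary}[determination by streamlines]\label{same}
Let $u$ be a smooth solution of \eqref{SE} in $\R^3$ with bounded vorticity. Let $f$ be a smooth positive function on $\{u\ne0\}$ such that $fu$ also solves \eqref{SE} there, for some pressure. Then, near each point of an open dense subset of $\{\nabla f\neq0\}$, the flow $u$ is rectilinear or screw symmetric. In particular, $f$ is locally constant if $u$ is neither rectilinear nor screw symmetric on any nonempty open subset of $\{u\neq0\}$.
\end{corollary}

\begin{proof}
From $\dv u=\dv(fu)=0$ we get $u\cdot\nabla f=0$. As in Lemma~\ref{transport}(i), the open set $\Omega=\{\nabla f\neq0\}$ is then a union of trajectories.

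The acceleration of $fu$ is $-f^2\nabla p$, and it must be a gradient. Hence $\nabla f\times\nabla p=0$. On $\Omega$ the vector $\nabla p$ is therefore a multiple of $\nabla f$, so $u\cdot\nabla p=0$.

Thus $u$ is localizable in $\Omega$. Its trajectories in $\Omega$ have constant nonzero speed, so they exist for all time and stay in $\Omega$. Condition $(C^\star)$ holds, and Theorem~\ref{global} applies.
\end{proof}

\end{document}
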